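\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\,\mathrm{d}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dvg}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\allowdisplaybreaks

\title[Boundary regularity for nonlocal kinetic equations]{H\"older regularity up to the boundary for nonlocal kinetic equations and the non-cutoff Boltzmann equation}
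\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the De Giorgi--Nash--Moser H\"older estimate up to the boundary for kinetic equations with a nonlocal diffusion of any order $2s\in(0,2)$, measurable kernels and specular reflection. The domain is smooth and need not be convex. The result applies to the Boltzmann equation without cutoff, conditional on macroscopic bounds. For $s<1/2$ the curvature of the wall is a supercritical force, which we handle by a growth lemma that is uniform in the bouncing frequency. For walls that are not purely specular, we show that continuity holds in general if and only if $s\ge1/2$ or the domain is convex.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the boundary behavior of bounded weak solutions to
\begin{equation}\label{eq:main}
\partial_t f+v\cdot\nabla_x f=Lf+h\quad\text{in } I\times\Omega\times\R^d .
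\end{equation}
The interval $I$ is open and bounded, and $\Omega\subset\R^d$, $d\ge2$, is a smooth bounded domain with outer normal $n$. The operator
\[
Lf(v)=\mathrm{p.v.}\int_{\R^d}\big(f(\tilde v)-f(v)\big)K(t,x,v,\tilde v)\d\tilde v
\]
acts on the velocity variable and has a measurable kernel $K\ge0$. The boundary $\Sigma=I\times\partial\Omega\times\R^d$ splits into the outgoing, incoming and grazing sets $\Sigma_+$, $\Sigma_-$, $\Sigma_0$, according to the sign of $v\cdot n$. With $\cR v=v-2(v\cdot n)n$ and a constant $\iota\in[0,1]$, we impose
\begin{equation}\label{eq:bc}
f=(1-\iota)\,f\circ\cR+\iota\,g\quad\text{on }\Sigma_- .
\end{equation}
Our main interest is specular reflection, $\iota=0$.

Fix $s\in(0,1)$. We omit $(t,x)$ from the notation and put $K^a(v,\tilde v)=\frac12(K(v,\tilde v)-K(\tilde v,v))$. We assume that for every $R$ there is $\Lambda=\Lambda_R\ge2$ such that, for almost all $(t,x,v)$ with $|v|<R$, all $0<\eps<r\le1$ and all balls $B\ni v$ of radius at most $1/\Lambda$,
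\begin{gather}
\int_{|\xi|>r}K(v,v+\xi)\d\xi+\int_{r<|\xi|<1}K(v+\xi,v)\d\xi\le\Lambda r^{-2s},\label{Kup}\tag{$K_\le$}\\
\big|\{\tilde v\in B:\ K(v,\tilde v)\ge\Lambda^{-1}|v-\tilde v|^{-d-2s}\}\big|\ge\Lambda^{-1}|B|,\label{Klow}\tag{$K_\ge$}\\
\Big|\int_{\eps<|\xi|<r}K^a(v,v+\xi)\d\xi\Big|\le\Lambda,\qquad
\Big|\int_{\eps<|\xi|<r}\xi\,K^a(v,v+\xi)\d\xi\Big|\le\Lambda r^{1-2s}.\label{Kc}\tag{$K_{\rm c}$}
\end{gather}
The integrals in \eqref{Kc} are also assumed to converge as $\eps\to0$. These conditions are modeled on \cite{ImSi20,ChSi20}. They hold for symmetric kernels comparable to $|v-\tilde v|^{-d-2s}$ and for the Boltzmann kernel.

When $f$ does not depend on $x$, the local theory for the former class was completed by Kassmann and Weidner \cite{KaWe24a}, who proposed kinetic equations as a further challenge. They later found that the Harnack inequality is false for \eqref{eq:main}, see \cite{KaWe24b}. The interior H\"older estimate does hold. It was proved by Imbert and Silvestre \cite{ImSi20} and is the basis of their conditional regularity theorem for the Boltzmann equation in a periodic box \cite{ImSi22}. The extension of that program to a gas in a container is among the open problems in \cite{ImSi20b}. We establish the H\"older estimate in this setting.

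\subsection*{Main results}
Throughout, $K$ satisfies \eqref{Kup}, \eqref{Klow} and \eqref{Kc}. We fix $I'\Subset I$ and $R>0$, and $\|h\|$ denotes the supremum of $|h|$ over $\{|v|<R+4\}$. Weak solutions are introduced in Definition~\ref{def:sol}.

\begin{theorem}[specular reflection]\label{thm:spec}
Let $s\in(0,1)$ and $\iota=0$. Every bounded weak solution of \eqref{eq:main}, \eqref{eq:bc} satisfies
\[
\|f\|_{C^\alpha(I'\times\overline\Omega\times B_R)}\le C\big(\|f\|_{L^\infty}+\|h\|\big).
\]
The constants $\alpha>0$ and $C$ depend only on $d,s,R,\Lambda_{R+4},\Omega$ and $\dist(I',\partial I)$.
\end{theorem}

For all other values of $\iota$, the answer depends on the order and on the geometry.

\begin{theorem}[partial accommodation]\label{thm:acc}
Let $\iota\in(0,1]$. Assume that $s\ge1/2$ or that $\Omega$ is convex. Let $g$ be bounded, with modulus of continuity $\omega_g$ on $\{|v|<R+4\}$. Every bounded weak solution of \eqref{eq:main}, \eqref{eq:bc} satisfies, for $z_1,z_2\in I'\times\overline\Omega\times B_R$,
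\[
|f(z_1)-f(z_2)|\le C\big(\|f\|_{L^\infty}+\|g\|_{L^\infty}+\|h\|\big)|z_1-z_2|^\alpha+C\omega_g(|z_1-z_2|^\alpha).
\]
The constants now depend also on $\iota$.
\end{theorem}

If $s<1/2$ and $\iota>0$, then discontinuities form in every non-convex domain, see Example~\ref{ex}.

We apply these results to the Boltzmann equation
\begin{equation}\label{eq:boltz}
\partial_tf+v\cdot\nabla_xf=\int_{\R^d}\int_{\mathbb S^{d-1}}\big(f(v_*')f(v')-f(v_*)f(v)\big)|v-v_*|^\gamma\mathsf b(\vartheta)\d\sigma\d v_* .
\end{equation}
Here $v',v_*'=\frac12(v+v_*)\pm\frac12|v-v_*|\sigma$, and $\vartheta$ is the angle between $\sigma$ and $v-v_*$. After the usual symmetrization, $\mathsf b$ vanishes for $\vartheta>\pi/2$ and is comparable to $\vartheta^{1-d-2s}$ on $(0,\pi/2]$.

\begin{theorem}[Boltzmann equation]\label{thm:boltz}
Let $s\in(0,1)$ and $-d<\gamma\le2-2s$. Let $f$ be a weak solution of \eqref{eq:boltz} in $I\times\Omega\times\R^d$ such that almost everywhere
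\begin{equation}\label{eq:hydro}
0\le f\le M_0,\qquad\int f\d v\ge M_0^{-1},\qquad\int(1+|v|^2)f\d v\le M_0 .
\end{equation}
\begin{itemize}
\item[(i)] Under specular reflection, $\|f\|_{C^\alpha(I'\times\overline\Omega\times B_R)}\le C$.
\item[(ii)] Assume the Maxwell condition, that is, \eqref{eq:bc} with $\iota>0$ and
\[
g(t,x,v)=\mathcal M(x,v)\int f(t,x,\tilde v)(\tilde v\cdot n)_+\d\tilde v
\]
for a smooth wall Maxwellian $\mathcal M$. Assume also $f\le M_0(1+|v|)^{-d-2}$. If $s\ge1/2$ or $\Omega$ is convex, then $f$ has a modulus of continuity on $I'\times\overline\Omega\times B_R$.
\end{itemize}
The constants and the modulus depend on $f$ only through $M_0$.
\end{theorem}

\begin{remark}
We comment on the scope of these results.
\begin{itemize}
\item[(i)] For $0<\gamma+2s\le2$, Ouyang and Silvestre \cite{OuSi24} bound $f$ at positive times in terms of the other two bounds in \eqref{eq:hydro} and an upper bound on the entropy density. In this range, the H\"older norm in Theorem~\ref{thm:boltz}(i) is therefore controlled by macroscopic quantities alone.
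\item[(ii)] Inverse power law potentials in $\R^3$ have $\gamma+2s=1-2s$. For them the range in (i) is exactly $s<1/2$, which is the difficult case of Theorem~\ref{thm:spec}.
\item[(iii)] The curvature of $\partial\Omega$ may change sign and may vanish to infinite order. We know of no earlier continuity result for \eqref{eq:main} or \eqref{eq:boltz} at a curved specular wall, even in a ball.
\item[(iv)] We do not treat higher regularity. Our proof uses compactness, so $\alpha$ is not explicit, and we do not claim uniformity as $s\to1$.
\end{itemize}
\end{remark}

\subsection*{Related results}
Interior H\"older estimates with rough coefficients can be found in \cite{GIMV19,GuIm23} for second order kinetic equations and in \cite{ImSi20,Sto19,Loh24} for nonlocal ones. For second order equations the boundary theory is well developed. Specular reflection is treated by a mirror extension in \cite{GHJO20,DGY22}. Silvestre \cite{Sil22} and Zhu \cite{Zhu24} prove H\"older estimates up to the boundary. K.~Kim and Weidner \cite{KiWe26b} treat Maxwell conditions, and their H\"older estimate is the second order counterpart of Theorem~\ref{thm:acc}. Optimal exponents are studied in \cite{RoWe25,KiWe26a}. From these works we take the mirror extension and the extension of subsolutions by zero.

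With angular cutoff, the Boltzmann equation does not regularize. Continuity propagates in convex domains \cite{Guo10}, and discontinuities form in non-convex ones under in-flow, diffuse and bounce-back conditions \cite{Kim11}. Under specular reflection, H\"older regularity propagates outside a convex obstacle \cite{KiLe24}. Without cutoff, bounded solutions near equilibrium in general domains are constructed in \cite{Den23}.

\subsection*{Strategy of proof}
Let $y$ be the distance to the wall and $w$ the inward normal velocity. After flattening and mirror extension, a particle near the grazing set obeys
\[
\dot y=w,\qquad\dot w\approx-\kappa(t)\sgn(y),
\]
where $\kappa(t)$ is the second fundamental form along a geodesic of $\partial\Omega$. During a time $\tau$ this force changes the velocity by about $\kappa\tau$, whereas $L$ changes it by $\tau^{1/(2s)}$. The force is thus a perturbation if $s\ge1/2$, and it dominates on small scales if $s<1/2$. In that range, bounded divergence-free drifts can destroy continuity \cite{SVZ13}, so the structure of the force has to be used. We do this in two steps.

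\subsubsection*{A uniform growth lemma}
Where $\kappa>0$, a particle bounces many times before $L$ has an effect. After rescaling, the transport operator contains a fast oscillation of frequency $\lambda\gg1$. Proposition~\ref{prop:growth} is a growth lemma whose constants do not depend on $\lambda$. We localize with functions of the energy $w^2+2\kappa|y|$, which is the quantity in Guo's velocity lemma \cite{Guo10}. We then gain integrability twice: in $(y,v)$ from the fast motion, and in the remaining variables from the equation integrated over $(y,w)$. The argument is applied to a logarithm of the solution, as in Moser's method and its kinetic version \cite{GuIm23}. As in \cite{KaWe24a}, the long jumps supply a term with a good sign.

\subsubsection*{Selection of scales}
We do not prove decay of oscillation on every scale. A pigeonhole argument gives a long range of scales on which $\kappa$ is negligible, or is close to a positive or a negative monomial. Borrowing the terminology of \cite{MeSj78}, we call the last two cases gliding and diffractive. In those cases we replace nested cylinders by a Lyapunov function and argue as in the proof of Harris' theorem in \cite{HaMa11}. The same function carries the resulting estimate across the smaller scales.

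\subsection*{Outline}
Section~\ref{sec:prelim} contains the solution concept and auxiliary results. We prove the growth lemma in Section~\ref{sec:growth} and the oscillation estimates in Section~\ref{sec:osc}. Theorems~\ref{thm:spec} and~\ref{thm:acc} are proved in Section~\ref{sec:main}, which ends with the counterexample. Section~\ref{sec:boltz} treats the Boltzmann equation.

\section{Preliminaries}\label{sec:prelim}

We write $\xi=\tilde v-v$ and $\tilde u=u(\tilde v)$. For a function $\zeta(t,x,v)$ we put
\[
\|\zeta\|_*=\sup_{t,x}\|\zeta(t,x,\cdot)\|_{C^2}.
\]
Jumps with $|\xi|\ge1$ contribute at most $2\Lambda\|f\|_{L^\infty}$ to $Lf$, and we move them into $h$. So we may assume $K=0$ for $|\xi|\ge1$. Then \eqref{Kup} gives
\begin{equation}\label{eq:mom}
\int\min\{1,|\xi|^2/r^2\}\big(K(v,v+\xi)+K(v+\xi,v)\big)\d\xi\le Cr^{-2s}\qquad\text{for all }r>0 .
\end{equation}
For $0<\rho\le1$, let $L_\rho$ be the operator with kernel $K\mathbf 1_{|\xi|<\rho}$, and let
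\[
\Gamma_\rho(u)(v)=\int_{|\xi|<\rho}(\tilde u-u)^2K\d\tilde v .
\]

\begin{lemma}\label{lem:form}
The following statements hold uniformly in $(t,x)$ and locally uniformly in $v$.
\begin{itemize}
\item[(i)] $\Gamma_\rho$ is bounded from $H^s_{loc}$ to $L^1_{loc}$, and $L_\rho$ is bounded from $H^s_{loc}$ to $H^{-s}_{loc}$. The principal value converges weakly in $H^{-s}_{loc}$.
\item[(ii)] For $u\in H^s_{loc}$ and $\zeta\in C^2_c$,
\begin{equation}\label{eq:form}
\langle L_\rho u,\zeta\rangle=-\frac12\iint_{|\xi|<\rho}(\tilde u-u)(\tilde\zeta-\zeta)K-\int u\,N_\rho\zeta .
\end{equation}
The function $N_\rho\zeta$ is supported in the $\rho$-neighborhood of $\supp\zeta$, has integral zero, and satisfies $|N_\rho\zeta|\le C\rho^{-2}\|\zeta\|_{C^2}$.
\item[(iii)] For compactly supported $u$, we have $\|u\|_{H^s}^2\le C\int\Gamma_\rho(u)+C\rho^{-2}\|u\|_{L^2}^2$.
\end{itemize}
\end{lemma}

\begin{proof}
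The bounds in (i) are proved in \cite[Sections 4 and 5]{ImSi20} from the upper bounds and the cancellation conditions. They hold uniformly for the kernels $K\mathbf 1_{\eps<|\xi|<\rho}$. For these kernels, symmetrization gives \eqref{eq:form} with
\[
N_\rho\zeta(v)=\int_{\eps<|\xi|<\rho}(\zeta+\tilde\zeta)K^a\d\tilde v .
\]
This function has integral zero by antisymmetry. By Taylor's formula, \eqref{Kc} and \eqref{eq:mom}, it is bounded as stated and converges as $\eps\to0$. This proves (ii) and, by density, the convergence in (i).

Chaker and Silvestre \cite[Theorem 1.2]{ChSi20} show that $\iint(\tilde u-u)^2K\ge c[u]_{H^s}^2$ whenever \eqref{Klow} holds for all $v$ and all balls containing $v$. Let $S$ be the unit neighborhood of $\supp u$. We apply their theorem to the kernel
\[
K\mathbf 1_{\{v\in S,\ |\xi|<1\}}+|\xi|^{-d-2s}\mathbf 1_{\{v\notin S\text{ or }|\xi|>1/(2\Lambda)\}} .
\]
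Its energy is at most $\int\Gamma_\rho(u)+C\rho^{-2s}\|u\|^2_{L^2}$, which gives (iii).
\end{proof}

\begin{remark}\label{rem:adm}
We will substitute $v=v_0+rA\hat v$ and $\hat K=r^{d+2s}|\det A|K$. Here $r\le1$ and $|A|,|A^{-1}|\le2$, and $v_0$ and $A$ may depend on $(t,x)$. This preserves \eqref{eq:mom}, \eqref{Klow} and Lemma~\ref{lem:form}, with controlled constants. For \eqref{Klow}, note that each point of such an ellipsoid lies in an inscribed ball of comparable size. For (ii), split the kernel at $|A\hat\xi|=\rho/2$; the remaining jumps have mass at most $C\rho^{-2s}$. We call kernels with these properties \emph{admissible}.
\end{remark}

\begin{definition}[weak solutions]\label{def:sol}
Let $h$ be bounded on bounded sets. A function $f\in L^\infty(I\times\Omega\times\R^d)\cap L^2_{loc}(I\times\overline\Omega;H^s_{loc})$ is a bounded weak solution if \eqref{eq:main} holds in the sense of distributions. Condition \eqref{eq:bc} refers to the trace provided by the next lemma.
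\end{definition}

\begin{lemma}\label{lem:green}
A bounded weak solution has a bounded trace on $\Sigma_\pm$. For $\Phi\in C^{1,1}(\R)$ and $\zeta\in C^\infty_c(I\times\overline\Omega\times\R^d)$,
\begin{equation}\label{eq:green}
-\int\Phi(f)(\partial_t+v\cdot\nabla_x)\zeta+\int_\Sigma\Phi(f)\,\zeta\;v\cdot n=\big\langle Lf+h,\Phi'(f)\zeta\big\rangle .
\end{equation}
Moreover, with $D_\Phi=\Phi(\tilde f)-\Phi(f)-\Phi'(f)(\tilde f-f)$,
\begin{equation}\label{eq:chain}
\Phi'(f)Lf=L_\rho\Phi(f)-\int_{|\xi|<\rho}D_\Phi K\d\tilde v+\Phi'(f)\int_{|\xi|>\rho}(\tilde f-f)K\d\tilde v .
\end{equation}
\end{lemma}

\begin{proof}
The claim is local. Let $f_\eps$ be the convolution of $f$ in $(t,x)$ with a mollifier that is shifted into $\Omega$. Then $f_\eps\to f$ in $L^2H^s_{loc}$. By Lemma~\ref{lem:form}(i), also $(\partial_t+v\cdot\nabla_x)f_\eps\to Lf+h$ in $L^2H^{-s}_{loc}$. Green's formula for $(f_\eps-f_{\eps'})^2$ with the test function $(v\cdot n)\zeta$ shows that the boundary values of $f_\eps$ converge locally in $L^2$ with weight $(v\cdot n)^2$. They are uniformly bounded, and $\Phi'(f_\eps)\zeta$ converges weakly in $L^2H^s$. Hence Green's formula for $\Phi(f_\eps)$ passes to the limit. Finally, \eqref{eq:chain} is an algebraic identity for truncated kernels, and Lemma~\ref{lem:form}(i) removes the truncation.
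\end{proof}

If $s<1/2$, then $L\psi$ is locally bounded for every locally Lipschitz $\psi$. So barriers are available.

\begin{lemma}[comparison]\label{lem:comp}
Let $s<1/2$, let $\psi$ be locally Lipschitz, and put $G=f-\psi$. Assume that, for $t_1<t<t_2$, the set $\{G>0\}$ is bounded, that $(\partial_t+v\cdot\nabla_x-L)\psi\ge h$ on this set, and that $G_+\le G_+\circ\cR$ on $\Sigma_-$. If $\|G_+(t)\|_{L^2}\to0$ as $t\downarrow t_1$, then $G\le0$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:green} to $G$, with $\Phi(G)=G_+^2$ and $\rho=1$. Take $\zeta\ge0$ depending only on $t$ in the unit neighborhood of $\{G>0\}$. The boundary term and $D_\Phi$ are nonnegative, and the double integral in \eqref{eq:form} vanishes. Hence $\frac{\mathrm d}{\mathrm dt}\int G_+^2\le C\int G_+^2$.
\end{proof}

The next lemma replaces the Poincar\'e inequality when only increments of one sign are controlled.

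\begin{lemma}\label{lem:poinc}
Let \eqref{Klow} hold in a ball $B$, and let $A,\eta>0$. There is $\rho=\rho(d,s,\Lambda,|B|,A,\eta)>0$ with the following property. If $u:B\to[0,1]$ satisfies
\[
\|u\|_{H^s(B)}\le A,\qquad\iint_{B\times B}(u-\tilde u)_+^3K\mathbf 1_{|\xi|>\rho}\le\rho ,
\]
then $\int_B|u-u_B|\le\eta$, where $u_B$ is the mean of $u$.
\end{lemma}

\begin{proof}
Otherwise there are $u_i$ and $K_i$, with $\rho_i\to0$, such that $u_i$ converges in $L^2(B)$ to a nonconstant function $u$. Let $e(v,\tilde v)$ be a weak$^*$ limit of the indicator functions of $\{K_i\ge\Lambda^{-1}|\xi|^{-d-2s}\}$. Then $(u-\tilde u)_+e=0$ almost everywhere. Moreover, $\int_{B'}e(v,\tilde v)\d\tilde v\ge|B'|/\Lambda$ for every small ball $B'\subset B$ and almost every $v\in B'$.

Choose a superlevel set $E$ of $u$ with $0<|E|<|B|$. If $|E\cap B'|>0$, the two properties of $e$ give $|E\cap B'|\ge|B'|/\Lambda$. So, for small $r$, the continuous function $z\mapsto|E\cap B_r(z)|/|B_r|$ omits $(0,1/\Lambda)$ on the connected set $\{z:B_r(z)\subset B\}$. It is not identically zero, so it is at least $1/\Lambda$. This is impossible at a density point of $B\setminus E$.
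\end{proof}

We also need a transfer of regularity in the spirit of \cite{Bou02}. We prove an $L^1$ version by H\"ormander's commutator argument \cite{Hor67}.

\begin{lemma}\label{lem:transfer}
Let $U\in L^1(\R\times\R^m\times\R^m)$ have compact support contained in $\{|v|\le R\}$. Assume that $\|U\|_{L^1}\le A$ and that, for all $c\in\R^m$ and all smooth $\zeta$,
\[
\|U(t,x,v+c)-U\|_{L^1}\le A|c|^s,\qquad\Big|\int U(\partial_t+v\cdot\nabla_x)\zeta\Big|\le A\|\zeta\|_* .
\]
Then $\|U(\cdot+z)-U\|_{L^1}\le C(m,s,R)A|z|^{s/12}$ for all $z\in\R^{1+2m}$.
\end{lemma}

\begin{proof}
Let $\delta\le1$, $\eps=\delta^{1/4}$, $\tau=\delta/\eps$ and $|c|\le\eps$. Take a smooth function bounded by $1$, and let $\zeta$ be its convolution with Gaussians of width $\delta$ in $x$ and width $\eps$ in $v$. Put
\[
E_\tau\zeta=\zeta(t+\tau,x+\tau v,v),\qquad V_c\zeta=\zeta(t,x,v+c).
\]
Then $V_{-c}E_{-\tau}V_cE_\tau\zeta=\zeta(t,x+\tau c,v)$. Each factor $V_{\pm c}$ changes $\int U\zeta$ by at most $A\eps^s$. Each factor $E_{\pm\tau}$ changes it by at most $CA\tau\eps^{-2}$, because all intermediate functions satisfy $\|\cdot\|_*\le C\eps^{-2}$. Removing the convolution in $v$ costs $CA\eps^s$. If $U_\delta$ denotes the convolution in $x$, duality gives
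\[
\|U_\delta(t,x+e,v)-U_\delta\|_{L^1}\le CA\delta^{s/4}(1+|e|/\delta).
\]
This holds first for $|e|\le\delta$, and then for all $e$ by the triangle inequality.

The semigroup property yields $\|U_{2\delta}-U_\delta\|_{L^1}\le CA\delta^{s/4}$. Summing over dyadic scales, we get $\|U-U_\delta\|_{L^1}\le CA\delta^{s/4}$. This settles translations in $x$.

Let $W$ be the convolution of $U$ in $(x,v)$ at scale $\delta$. Then $\|W-U\|_{L^1}\le CA\delta^{s/4}$, and $\partial_tW$ is a measure of mass at most $CA\delta^{-2}$. For a translation by $t_1$ in time, choose $\delta=|t_1|^{1/3}$.
\end{proof}

\section{Proof of the uniform growth lemma}\label{sec:growth}

Write $x=(x',y)$ and $v=(v',w)$ with $y,w\in\R$. We consider the operators
\begin{equation}\label{eq:model}
\cT_0=\partial_t+v'\cdot\nabla_{x'}+\lambda\big(w\partial_y-k(t)\sgn(y)\partial_w\big),\qquad\cT=\cT_0+b(t,x,v)\cdot\nabla_v ,
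\end{equation}
where
\begin{equation}\label{eq:coef}
\lambda\ge1,\qquad\Lambda^{-1}\le k\le\Lambda,\qquad|k'|+|b|+|\dvg_vb|\le\Lambda .
\end{equation}
Free transport with a bounded force is included: take $\lambda=k=1$ and add $\sgn(y)e_d$ to $b$. No constant in this section depends on $\lambda$. We use the weight $\varpi=(1+|x|+|v|)^s$ and the sets
\[
\cO_R=(-1,1)\times B_R\times B_R,\quad Q^-=(-1,-\tfrac12)\times B_1\times B_1,\quad Q_R^+=(-\tfrac14,\tfrac14)\times B_R\times B_R .
\]

\begin{proposition}[uniform growth lemma]\label{prop:growth}
For every $R\ge1$ there is $\theta>0$, independent of $\lambda$, with the following property. Assume that \eqref{eq:coef} holds and that $K$ is admissible in $\cO_{1/\theta}$. Let $F\ge-\theta\varpi$ be a bounded function on $(-1,1)\times B_{1/\theta}\times\R^d$ that belongs locally to $L^2H^s_v$. Assume that
\begin{equation}\label{eq:super}
\cT\Phi(F)\le\Phi'(F)(LF-\theta)\quad\text{in }\mathcal D'(\cO_{1/\theta})
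\end{equation}
for every convex $\Phi\in C^{1,1}$ that vanishes on $[1,\infty)$. If $|\{F\ge1\}\cap Q^-|\ge\frac12|Q^-|$, then $F\ge\theta$ in $Q_R^+$.
\end{proposition}

\subsection{The logarithmic transform}
Let $M\ge3$ and $\bar F=F+2e^{-M}$. Define
\[
u=\frac1M\log_+\frac1{\max\{\bar F,e^{-M}\}}\in[0,1],\qquad u_l=(u-l)_+\quad(l\ge0).
\]
Suppose that $\theta\le e^{-M}$ is small enough in terms of $M$. Then $\bar F\ge e^{-M}$ in $\cO_{M+1}$. By \eqref{eq:mom}, also $\int(e^{-M}-\bar F(\tilde v))_+K\d\tilde v\le e^{-M}$ in $\cO_M$.

We use \eqref{eq:super} and \eqref{eq:chain} with $\Phi(F)=u_l^2$, extended linearly for $\bar F<e^{-M}$. In $\cO_{M+1}$ the function $u_l$ is a nonnegative convex function of $F$. Hence $D_\Phi\ge(\tilde u_l-u_l)^2$ there. Moreover,
\[
\Phi'(F)=-\frac{2u_l}Me^{Mu},\qquad\bar F(\tilde v)\ge e^{-M\tilde u}-\big(e^{-M}-\bar F(\tilde v)\big)_+ .
\]
Since $e^z\ge z_+^2/2$, we obtain in $\cO_M$, for all $l\ge0$ and $\rho\le1$,
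\begin{equation}\label{eq:log}
\cT(u_l^2)+\Gamma_\rho(u_l)+Mu_l\int_{|\xi|>\rho}(u-\tilde u)_+^2K\d\tilde v\le L_\rho(u_l^2)+\frac{C}{M\rho^{2}}\,u_l .
\end{equation}
By approximation, test functions need only be Lipschitz in $(t,x)$ and $C^2$ in $v$.

\subsection{Gain of integrability}
Let $H=|x'|^2+|v|^2+2k(t)|y|$. The terms containing $\lambda$ cancel in
\[
\cT H=2x'\cdot v'+2k'|y|+2b\cdot v .
\]

\begin{lemma}\label{lem:gain}
Let $R_1\ge1$, let $M$ be large in terms of $R_1$, and let $u$ satisfy \eqref{eq:log}. Let $\phi=\chi(t,H)$, where $\chi\ge0$ is smooth, has maximum $1$, and has compact support in $(-1,1)\times[0,R_1]$. Let $S$ be the $\rho$-neighborhood in $v$ of $\supp\phi$, and put
\[
U=\phi^2u_l^2,\qquad\bar U(t,x',v')=\iint U\d y\d w,\qquad A=\rho^{-2}\|\chi\|_{C^2}^2\,|S\cap\{u>l\}| .
\]
There are $p=p(d,s)>1$ and $C$, depending on $R_1$ but not on $M$, such that
\begin{gather}
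\int\phi^2\Gamma_\rho(u_l)+M\int\phi^2u_l\int_{|\xi|>\rho}(u-\tilde u)_+^2K+\|\phi u_l\|_{L^2H^s}^2\le CA,\label{eq:energy}\\
\Big|\int U\,\cT_0\zeta\Big|\le CA\|\zeta\|_*\quad\text{for all smooth }\zeta,\label{eq:dual}\\
\big\|U\big(t+\tfrac{t_1}\lambda,x'+\tfrac{x_1'}\lambda,y+y_1,v+v_1\big)-U\big\|_{L^1}\le CA|(t_1,x_1,v_1)|^{s/12},\label{eq:fast}\\
\|\bar U(\cdot+z)-\bar U\|_{L^1}\le CA|z|^{s/12},\label{eq:slow}\\
\|U\|_{L^p}\le CA.\label{eq:Lp}
\end{gather}
\end{lemma}

\begin{proof}
Let $\|\zeta\|_*\le1$ and $E=\|\chi\|_{C^2}$. Then $|\tilde\zeta\tilde\phi^2-\zeta\phi^2|\le C(E\phi|\xi|+E^2|\xi|^2)$. By Young's inequality,
\[
|\tilde u_l^2-u_l^2|\,|\tilde\zeta\tilde\phi^2-\zeta\phi^2|\le\phi^2(\tilde u_l-u_l)^2+CE^2|\xi|^2(u_l^2+\tilde u_l^2).
\]
Hence \eqref{eq:form} and \eqref{eq:mom} give $|\langle L_\rho(u_l^2),\zeta\phi^2\rangle|\le\frac12\int\phi^2\Gamma_\rho(u_l)+CA$. For $\zeta\ge0$ we test \eqref{eq:log} with $\zeta\phi^2$. Since $|\cT\phi|\le CE$, this yields
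\[
-\int U\cT_0\zeta+\int\zeta\phi^2\Big(\Gamma_\rho(u_l)+Mu_l\int_{|\xi|>\rho}(u-\tilde u)_+^2K\Big)\le\frac12\int\phi^2\Gamma_\rho(u_l)+CA .
\]
The choice $\zeta=1$ bounds the first two terms in \eqref{eq:energy}. The third is bounded by Lemma~\ref{lem:form}(iii), because $\int\Gamma_\rho(\phi u_l)\le2\int\phi^2\Gamma_\rho(u_l)+CA$. Replacing $\zeta$ by $(1\pm\zeta)/2$, we get \eqref{eq:dual} for $\zeta$ of arbitrary sign.

By \eqref{eq:energy} and the Cauchy--Schwarz inequality, $\|U(t,x,v+c)-U\|_{L^1}\le CA|c|^s$. We now use \eqref{eq:dual} in two ways. First we divide it by $\lambda$ and bound the force term by $C\|U\|_{L^1}\|\zeta\|_*$. This shows that Lemma~\ref{lem:transfer} applies to $\lambda^{-d}U(t/\lambda,x'/\lambda,y,v)$, and \eqref{eq:fast} follows. Next we take $\zeta$ independent of $(y,w)$. The terms containing $\lambda$ disappear, so Lemma~\ref{lem:transfer} applies to $\bar U$. This gives \eqref{eq:slow}.

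By the Sobolev embedding for $W^{s/24,1}$, there is $q=q(d,s)>1$ such that \eqref{eq:fast} and \eqref{eq:slow} imply, respectively,
\[
\|U\|_{L^1_{t,x'}L^q_{y,v}}\le CA,\qquad\|U\|_{L^q_{t,x'}L^1_{y,v}}\le CA .
\]
H\"older's inequality now gives \eqref{eq:Lp} with $2/p=1+1/q$.
\end{proof}

\subsection{Smallness in measure and conclusion}

\begin{lemma}\label{lem:small}
Let $u_i$ take values in $[0,1]$ and satisfy \eqref{eq:log} with $M_i\to\infty$. The coefficients $\lambda_i,k_i,b_i,K_i$ may vary, subject to fixed bounds in \eqref{eq:coef} and in the definition of admissibility. If each $u_i$ vanishes on half of $Q^-$, then $u_i\to0$ in $L^1_{loc}((-\frac12,1)\times\R^{2d})$.
\end{lemma}

\begin{proof}
We pass to subsequences freely. All norms are taken over fixed compact subsets of $(-1,1)\times\R^{2d}$.

Use \eqref{eq:energy} with $l=0$. It shows that $\|u_i\|_{L^2H^s}$ and $\int\Gamma_1(u_i)$ are bounded, and that $\iint_{|\xi|>\rho}(u_i-\tilde u_i)_+^3K_i\to0$ for each fixed $\rho$. Lemma~\ref{lem:poinc} and Chebyshev's inequality in $(t,x)$ give
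\[
\eta_i:=\|u_i^2-p_i\|_{L^1}\to0,\qquad\text{where }p_i(t,x)=\frac1{|B_1|}\int_{B_1}u_i^2\d v .
\]
Test \eqref{eq:log} with $\zeta\ge0$, $\|\zeta\|_*\le1$. The double integral in \eqref{eq:form} is at most $C\rho^{1-s}$, by the Cauchy--Schwarz inequality. Both $N_\rho\zeta$ and $\dvg_v(b_i\zeta)$ have integral zero in $v$. Hence
\[
-\int u_i^2\,\cT_0\zeta\le C\rho^{1-s}+C\rho^{-2}(\eta_i+M_i^{-1}).
\]
Since $\rho$ is arbitrary, we have, uniformly in such $\zeta$,
\begin{equation}\label{eq:limit}
-\int u_i^2\,\cT_0\zeta\le o(1).
\end{equation}

\emph{Case 1: $\lambda_i\to\lambda<\infty$.} By \eqref{eq:fast}, $u_i^2$ converges in $L^1$ to a function $m(t,x)$. The force term in \eqref{eq:limit} is $O(\eta_i)$. So $(\partial_t+v'\cdot\nabla_{x'}+\lambda w\partial_y)m\le0$ for every $v\in\R^d$.

\emph{Case 2: $\lambda_i\to\infty$.} Let $J_\delta$ be the mollification at scale $\delta/\lambda_i$ in $(t,x')$ and at scale $\delta$ in $y$. By \eqref{eq:fast}, $\|J_\delta p_i-p_i\|_{L^1}\le C\delta^{s/12}$. Choose $\chi_1\in C^\infty_c(\R^d)$ with $\int\chi_1=0$ and $\int v\chi_1=e_d$. For $|\varphi(t,x)|\le1$, take $\zeta=\chi_1(v)J_\delta\varphi$ in \eqref{eq:dual}, with $\phi=1$ on $\supp\zeta$. Divide by $\lambda_i$ and replace $u_i^2$ by $p_i$. Only one term survives the integration in $v$, and we find
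\[
\Big|\int p_i\,\partial_yJ_\delta\varphi\Big|\le\frac C{\lambda_i}+\frac{C\eta_i}\delta .
\]
Thus $\partial_yJ_\delta p_i\to0$ in $L^1$ for every $\delta$. It follows that $u_i^2-m_i(t,x')\to0$ in $L^1$, where $m_i$ is the mean of $p_i$ over $|y|<1$.

By \eqref{eq:slow}, the functions
\[
\iint\phi^2u_i^2\d y\d v=m_i\iint\phi^2\d y\d v+o(1)
\]
are precompact in $L^1$. The factor multiplying $m_i$ is uniformly Lipschitz. For suitable $\chi$, it is bounded below on any given compact set. Hence $u_i^2$ converges in $L^1$ to a function $m(t,x')$.

In \eqref{eq:limit} we now take
\[
\zeta=\varphi(t,x',v')\,k_i(t)\,\chi_2\big(w^2+2k_i(t)|y|\big),
\]
with nonnegative test functions $\varphi$ and $\chi_2$. Then $\cT_0\zeta=(\partial_t+v'\cdot\nabla_{x'})\zeta$ is bounded, and $\iint\zeta\d y\d w$ is a constant multiple of $\varphi$. Therefore $(\partial_t+v'\cdot\nabla_{x'})m\le0$ for every $v'\in\R^{d-1}$.

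In both cases the velocity is arbitrary. So $m$ is a nonincreasing function of $t$ alone. It is nonnegative and vanishes on half of $Q^-$. Hence $m=0$ for $t>-\frac12$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:growth}]
Choose $R_1$ so that $H<R_1-1$ in $Q_R^+$. For $j\ge0$ put
\[
D_j=\big\{|t|<\tfrac14+2^{-j-3},\ H<R_1-1+2^{-j}\big\},\quad l_j=\tfrac12-2^{-j-2},\quad Y_j=|D_j\cap\{u>l_j\}| .
\]
We apply \eqref{eq:Lp} with $l=l_j$, $\rho=c2^{-j}$, $\phi=1$ on $D_{j+1}$ and $S\subset D_j$. This gives $Y_{j+1}\le C^{j+1}Y_j^p$. So $Y_j\to0$ if $Y_0$ lies below a threshold that is independent of $M$ and $\lambda$.

Since $u=0$ where $F\ge1$, Lemma~\ref{lem:small} provides one value of $M$ for which $Y_0$ always lies below this threshold. We fix this $M$ and then $\theta$. Then $u\le\frac12$ in $Q_R^+$, and so $F\ge e^{-M/2}-2e^{-M}\ge\theta$ there.
\end{proof}

\section{Proof of the oscillation estimates}\label{sec:osc}

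Let $f$ be as in Theorem~\ref{thm:spec} or Theorem~\ref{thm:acc}. We normalize so that $|f|,|g|,\|h\|\le1$, and we put $\omega_g=0$ if $\iota=0$. We consider points $z_0=(t_0,x_0,v_0)$ with $t_0$ close to $I'$ and $|v_0|\le R$. By $\osc(z_0,\delta)$ we denote the essential oscillation of $f$ over the Euclidean ball $B_\delta(z_0)$, intersected with the domain. Radii and time scales are small in terms of the data, and $\alpha>0$ may decrease from line to line. We set
\[
a=\frac1{2s}-1 .
\]

\subsection{Coordinates and reduction of oscillation}
Near $x_0\in\partial\Omega$ we use normal coordinates $x=\Psi(q)$, in which $q_d$ is the signed distance to $\partial\Omega$ and $D\Psi(0)$ is orthogonal. We put $v=D\Psi(q)\eta$. Straight lines become the solutions of $\ddot q=P(q,\dot q)$, where $P$ is smooth. The transport operator becomes
\[
\partial_t+\eta\cdot\nabla_q+P\cdot\nabla_\eta .
\]
The domain becomes $\{q_d>0\}$, incoming velocities have $\eta_d>0$, and $\cR$ changes the sign of $\eta_d$.

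Given a reference curve $\bar q(t)$, we pass to the variables $q-\bar q(t)$ and $\eta-\dot{\bar q}(t)$, which we again call $x=(x',y)$ and $v=(v',w)$. The force is then $P-\ddot{\bar q}$. Away from $\Sigma_0$ we use the original coordinates and a straight reference line, so that there is no force. Finally, we rescale by
\begin{equation}\label{eq:scale}
t=t_1+\tau\hat t,\qquad v=\tau^{a+1}\hat v,\qquad x'=\tau^{a+2}\hat x',\qquad y=\lambda^{-1}\tau^{a+2}\hat y .
\end{equation}
This multiplies the force by $\tau^{-a}$, and it multiplies the source and the $v$-divergence of the force by $\tau$. The new kernel is admissible by Remark~\ref{rem:adm}.

Suppose that the rescaled equation reads $\cT f=Lf+h$, with \eqref{eq:model} and \eqref{eq:coef}, in the part of $\cO_{1/\eps}$ that lies in the domain. We distinguish two situations.
\begin{itemize}
\item[(O)] Either $\cO_{1/\eps}$ contains no incoming boundary point, or the domain is $\{y>0\}$ and $f=f\circ\cR$ on its boundary.
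\item[(A)] At least half of $Q^-$ lies outside the domain. On the incoming boundary in $\cO_{1/\eps}$, either $f\le0$, or the domain is $\{y>0\}$ and $f\le(1-\iota)f\circ\cR$ with $\iota>0$.
\end{itemize}

\begin{lemma}\label{lem:step}
For every $R_1\ge1$ there is $\eps\in(0,1)$, independent of $\lambda$, such that the following holds if $|h|\le\eps$. The assumed bounds on $f$ refer to $|t|<1$, $|x|<1/\eps$ and all $v$.
\begin{itemize}
\item[(i)] In situation \textup{(O)}, if $|f|\le1+\eps\varpi$, then $f\le1-\eps$ in $Q^+_{R_1}$ or $f\ge-1+\eps$ in $Q^+_{R_1}$.
\item[(ii)] In situation \textup{(A)}, if $f\le1+\eps\varpi$, then $f\le1-\eps$ in $Q^+_{R_1}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\theta$ be given by Proposition~\ref{prop:growth}, and let $\eps\le\theta$.

For (i), consider $F=1\pm f$. If there is no incoming boundary, extend $F$ by $1$ outside the domain and extend the coefficients in any admissible way. The boundary term in \eqref{eq:green} is nonnegative, so \eqref{eq:super} holds. In the specular case, extend $F$, $b$ and $K$ by the reflection $(y,w)\mapsto(-y,-w)$, which leaves $\cT_0$ invariant. The two boundary terms on $\{y=0\}$ cancel, and again \eqref{eq:super} holds. One of the two functions $F$ is at least $1$ on half of $Q^-$, so Proposition~\ref{prop:growth} applies to it.

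For (ii), read $\iota=1$ if $f\le0$ on the incoming boundary. For small $\eps$ we have $f\le1-\iota/2$ on the incoming boundary in $\cO_{1/\theta}$. So $F=\frac2\iota(1-f)$ satisfies $\Phi(F)=0$ there. Extend $F$ by $1$ and conclude as before.
\end{proof}

\begin{lemma}\label{lem:iter}
Let $|f|\le2$ and $|h|\le1$, and let $\ell$ be small. Suppose that, for every $\tau\in[\ell,\ell^{1/2}]$, the scaling \eqref{eq:scale} with $t_1=0$ and $\lambda=1$ leads to situation \textup{(O)}. Then the oscillation of $f$ on $\{|t|<\ell,\ |x|+|v|\le C'\ell^{a+2}\}$ is at most $C\ell^\alpha$, where $C$ depends on $C'$. If the scaling leads to situation \textup{(A)} instead, then $f\le C\ell^\alpha$ on this set.
\end{lemma}

\begin{proof}
Take $\eps$ from Lemma~\ref{lem:step} with $R_1=1$, and put $\eps_1=\eps/9$. Suppose that $|f-m|\le\omega(1+\eps_1\varpi)$ for $|t|<1$, in the variables of scale $\tau$, and that $\tau\le\eps\omega$. This is true for $\tau=\ell^{1/2}$, $m=0$ and $\omega=2$.

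Since $\varpi\le3$ in $Q_1^+$, Lemma~\ref{lem:step} gives $m'=m\pm2\eps\omega/3$ such that
\[
|f-m'|\le\omega':=(1-\eps/3)\omega\quad\text{in }Q_1^+ .
\]
At all other points with $|t|<\frac14$ we have $|f-m'|\le4\omega(|x|+|v|)^s$. Now replace $\tau$ by $(\eps_1/8)^2\tau$. This multiplies $(|x|+|v|)^s$ by at least $8/\eps_1$, so the hypothesis holds at the new scale with $m'$ and $\omega'$. The step can be repeated at least $c\log(1/\ell)$ times. In situation (A) we keep $m=0$ and use only the upper bounds.
\end{proof}

\subsection{Away from the grazing set}

\begin{proposition}\label{prop:away}
There is $\alpha>0$ such that the following holds for small $\delta$.
\begin{itemize}
\item[(i)] If $\dist(x_0,\partial\Omega)\ge\delta^\alpha$, or if $x_0\in\partial\Omega$ and $v_0\cdot n\ge\delta^\alpha$, then $\osc(z_0,\delta)\le C\delta^\alpha$. No boundary condition is needed for this.
\item[(ii)] If $x_0\in\partial\Omega$ and $v_0\cdot n\le-\delta^\alpha$, then $\osc(z_0,\delta)\le C\delta^\alpha+\omega_g(\delta^\alpha)$.
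\end{itemize}
\end{proposition}

\begin{proof}
Let $t_0=0$ and $\ell=\delta^{1/(a+2)}$, and use the reference line $x_0+tv_0$. There is $\alpha_1=\alpha_1(s)>0$ such that, for $\tau\le\ell^{1/2}$, the set $\cO_{1/\eps}$ corresponds to a subset of $B_{\delta^{2\alpha_1}}(z_0)$. If $\alpha\le\alpha_1$, then in case (i) this ball contains no incoming point. So Lemma~\ref{lem:iter} gives (i), with some exponent $\alpha_2\le\alpha_1$.

For (ii), let $\alpha\le\alpha_1\alpha_2$. We use \eqref{eq:bc}, together with (i) at the point $(0,x_0,\cR v_0)$ and radius $\delta^{\alpha_1}$. It follows that the incoming trace of $f$ in $B_{\delta^{2\alpha_1}}(z_0)$ takes values in an interval $[m_-,m_+]$ of length at most $C\delta^\alpha+\omega_g(\delta^\alpha)$. The points corresponding to $Q^-$ satisfy
\[
|x-x_0|\le C\tau,\qquad(x-x_0)\cdot n(x_0)\ge\tau\big(\delta^\alpha/2-\tau^{a+1}\big),
\]
so they lie outside $\Omega$. Thus $f-m_+$ and $m_--f$ are in situation (A), and Lemma~\ref{lem:iter} applies.
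\end{proof}

In particular, $f$ is continuous in the interior. Bounds at a fixed time can therefore serve as initial conditions in Lemma~\ref{lem:comp}.

\subsection{At the grazing set}

\begin{proposition}\label{prop:graze}
If $z_0\in\Sigma_0$ and $\delta$ is small, then $\osc(z_0,\delta)\le C\delta^\alpha+\omega_g(\delta^\alpha)$.
\end{proposition}

\begin{proof}
After replacing $t_0$ by $t_0+\delta$, it suffices to estimate $f$ in $B_{3\delta}(z_0)\cap\{t<t_0\}$. We take $t_0=0$. The boundary condition will be used only in $B_{\delta^\alpha/2}(z_0)$.

If $\iota>0$, we replace $f$ by $f-\sup g$ or by $\inf g-f$, with the extrema taken over that ball. Then $|f|\le2$ and $f\le(1-\iota)f\circ\cR$ on the incoming boundary, and we must show $f\le C\delta^\alpha$. In this case every bound on $|f-m|$ below is to be read as an upper bound on $f$, with $m=0$.

\medskip\noindent\emph{Step 1: Selection of scales.} In normal coordinates, let $q_0(t)$ be the geodesic of $\partial\Omega$ with initial data $(x_0,v_0)$. Thus $(q_0)_d=0$ and
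\[
\ddot q_0=P(q_0,\dot q_0)+\kappa(t)e_d,\qquad\kappa(t):=-P_d(q_0,\dot q_0).
\]
The derivatives of $\kappa$ are bounded in terms of $\Omega$ and $R$. If $\Omega$ is convex, then $\kappa\ge0$. Relative to $q_0$, the force is $-\kappa(t)e_d+O(|x|+|v|)$.

Let $N$ be the number of integers in $[0,a)$, and write
\[
\kappa(-T)=\sum_{i<N}c_iT^i+O(|T|^N).
\]
If $s\ge1/2$, then $N=0$, and we put $\ell=\delta^{1/(a+2)}$. Otherwise, put
\[
\nu=\tfrac s8(a-N+1)\in(0,a),\qquad\ell_0=\delta^{1/(a+2)},\qquad\ell_{i+1}=\ell_i^{\nu/a}.
\]
The $N+1$ intervals $(\ell_i^a,\ell_i^\nu)$, $0\le i\le N$, are disjoint. So one of them contains none of the numbers $|c_0|,\dots,|c_{N-1}|$. Let $\ell$ be the corresponding $\ell_i$. Then $\delta\le\ell^{a+2}$, and $\ell$ is at most a fixed positive power of $\delta$. For each $i<N$,
\[
|c_i|\le\ell^a\qquad\text{or}\qquad|c_i|\ge\ell^\nu .
\]

Suppose that the first alternative holds for all $i<N$; this includes the case $N=0$. Then $|\kappa(t)|\le C\tau^a$ for $|t|\le\tau$ and $\tau\in[\ell,\ell^{1/2}]$. The rescaled force in $\cO_{1/\eps}$ is at most $C+C\tau/\eps\le C+1$. We are in situation (O) if $\iota=0$ and in situation (A) if $\iota>0$, so Lemma~\ref{lem:iter} finishes the proof.

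From now on $s<1/2$, and $j<a$ is the first index with $|c_j|\ge\ell^\nu$. Put
\[
\kappa_*(T)=\kappa(-T)-\sum_{i<j}c_iT^i,\qquad T_1=\ell^{s/4}.
\]
For $0<T\le T_1$, both $T$ and $T^{a-j}$ are at most $\ell^{2\nu}\le\ell^\nu|c_j|$. Hence, uniformly as $\delta\to0$,
\begin{equation}\label{eq:mono}
\kappa_*(T)=(1+o(1))c_jT^j,\qquad T\kappa_*'(T)=(j+o(1))\kappa_*(T),\qquad T^a=o(|\kappa_*(T)|).
\end{equation}
Moreover, $|\kappa(-T)-\kappa_*(T)|\le C\ell^a$.

\medskip\noindent\emph{Step 2: The reference curve.} Let $-T_1\le t\le0$, and put $\langle t\rangle=\max\{|t|,\ell\}$. In the \emph{gliding case} $c_j>0$, we take $\bar q=q_0$ and $\bar\kappa(t)=\kappa_*(\langle t\rangle)$.

In the \emph{diffractive case} $c_j<0$, we have $\kappa(-T_1)<0$ by \eqref{eq:mono}. So $\Omega$ is not convex, and therefore $\iota=0$. We take $\bar\kappa=0$ and let $\bar q$ solve
\[
\ddot{\bar q}=P(\bar q,\dot{\bar q})+\big(\kappa(t)-\kappa_*(|t|)\big)e_d ,
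\]
with the same data as $q_0$ at $t=0$. The difference $p=\bar q-q_0$ satisfies $\ddot p=-\kappa_*(|t|)e_d+O(|p|+|\dot p|)$. Gronwall's inequality gives $|p|+|\dot p|\le C|c_j||t|^{j+1}$. Hence $\ddot p_d=(1+o(1))|c_j||t|^j$, and so
\begin{equation}\label{eq:diffr}
\dot{\bar q}_d(t)\le0,\qquad\bar q_d(t)\ge c|c_j||t|^{j+2}.
\end{equation}

In both cases the transport operator relative to $\bar q$ is
\[
Y=\partial_t+v\cdot\nabla_x+(-\bar\kappa(t)e_d+\beta)\cdot\nabla_v .
\]
For small $(x,v)$ we have $|\dvg_v\beta|\le C$ and
\begin{equation}\label{eq:beta}
|\beta|\le C(|x|+|v|)+C\begin{cases}|t|^a,&|t|\ge\ell,\\ \ell^j,&|t|<\ell.\end{cases}
\end{equation}

\medskip\noindent\emph{Step 3: A Lyapunov function.} Put $r(t)=\langle t\rangle^{a+1}$, so that $r^s=\langle t\rangle^{1/2}$. Define
\[
Z=\Big(r(t)^2+|v|^2+2\bar\kappa(t)y+\frac{|x|^2}{\langle t\rangle^2}\Big)^{1/2},\qquad\mu=\frac{s(j+1)}2\in\Big[\frac s2,\frac14\Big).
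\]
In the domain we have $\bar\kappa y\ge0$. Since $v=\eta-\dot{\bar q}$ and $\dot{\bar q}_d\le0$, we also have $Z\ge Z\circ\cR$ on $\Sigma_-$.

For $|t|>\ell$, \eqref{eq:mono} and \eqref{eq:beta} give
\begin{align*}
-YZ^2&=\frac{r^2}{s|t|}+2\kappa_*'(|t|)\,y\,\mathbf 1_{c_j>0}-2\beta\cdot v-\frac{2|x|^2}{|t|^3}-\frac{2x\cdot v}{t^2}\\
&\le\frac{(j+o(1))\,2\bar\kappa y+\frac12|v|^2}{|t|}+CZ^2+\frac{CrZ}{|t|}\le\frac{j+1}{|t|}Z^2+\frac{CrZ}{|t|}.
\end{align*}
The function $Z\ge r$ is $1$-Lipschitz in $v$. Hence $|\tilde Z^s-Z^s|\le\min\{|\xi|^s,r^{s-1}|\xi|\}$. Since $2s<1$, it follows from \eqref{eq:mom} that $|LZ^s|\le Cr^{-s}$. Altogether,
\[
(Y-L)Z^s\ge-\frac\mu{|t|}Z^s-C|t|^{-1/2}.
\]

Let $\ell\le T\le T_1$, $|m|\le10$ and $B\ge T_1^{-1/4}$. If $\iota>0$, assume also $m\ge0$. We claim that, for a constant $C_0$,
\begin{equation}\label{eq:lyap}
\begin{split}
&f\le m+BZ^s\ \text{ at }t=-T\\
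&\qquad\Longrightarrow\quad f\le m+B\big((T/|t|)^\mu Z^s+C_0T^{1/2}\big)\ \text{ for }-T\le t\le-\ell .
\end{split}
\end{equation}
To see this, consider
\[
\psi=m+B\Big((T/|t|)^\mu Z^s+C\int_{|t|}^T(T/t')^\mu(t')^{-1/2}\d t'\Big).
\]
On the set $\{f>\psi\}$ we have $Z^s\le12T_1^{1/4}$, so this set lies within a power of $\delta$ of $z_0$. There $(Y-L)\psi\ge1$ if $C$ is large. On $\Sigma_-$ we have $\psi\ge\psi\circ\cR$, and hence $f-\psi\le(1-\iota)(f-\psi)\circ\cR$. So Lemma~\ref{lem:comp}, applied in the coordinate patch, proves \eqref{eq:lyap}. If $\iota=0$, the same holds for $-f$.

\medskip\noindent\emph{Step 4: Iteration.} Put $V=Z^s|t|^{-1/2}$. We claim that there is $\eps_1\in(0,\frac1{10}]$ with the following property. Let $\ell^{s/2}\le T\le T_1/2$ and $(2T/T_1)^{1/2}\le\omega\le2$. Then
\begin{equation}\label{eq:harris}
\begin{split}
&|f-m|\le\omega(1+\eps_1V)\ \text{ at }t=-2T\\
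&\qquad\Longrightarrow\quad|f-m'|\le(1-\eps_1)\omega(1+\eps_1V)\ \text{ at }t=-T
\end{split}
\end{equation}
for some $m'$.

Since $V=1$ on the reference curve, the hypothesis forces $|m|\le6$. We apply \eqref{eq:lyap} with $B=\eps_1\omega(2T)^{-1/2}$, which exceeds $T_1^{-1/4}$ for small $\delta$. This gives
\begin{equation}\label{eq:drift}
|f-m|\le\omega\Big(1+\eps_1\Big(\frac{|t|}{2T}\Big)^{1/4}V+\eps_1C_0\Big)\qquad\text{for }-2T\le t\le-T/2 .
\end{equation}

Now rescale by \eqref{eq:scale} with $t_1=-T$ and $\tau=T/2$. In the gliding case, take $\lambda=\tau^{-a}\kappa_*(T)$. By \eqref{eq:mono} and \eqref{eq:beta}, the rescaled operator satisfies \eqref{eq:model} and \eqref{eq:coef}, with $k=\kappa_*(|t|)/\kappa_*(T)$. The domain is $\{y>0\}$. So we are in situation (O) if $\iota=0$ and in situation (A) if $\iota>0$. In the diffractive case, take $\lambda=1$. By \eqref{eq:diffr} and \eqref{eq:mono}, the rescaled distance from the reference curve to the boundary tends to infinity as $\delta\to0$. So we are in situation (O).

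In either case $V\le C\varpi$ in the rescaled variables. At time $-T$, the set $\{V\le40(C_0+1)\}$ is contained in $Q^+_{R_1}$, for some $R_1$ independent of $\lambda$ and $T$. Let $\eps$ be given by Lemma~\ref{lem:step} for this $R_1$. Choose $\eps_1$ so small that $\eps_1(V+C_0+2)\le\eps\varpi$. The source term for $(f-m)/\omega$ is at most $T/\omega\le T^{1/2}\le\eps$. By \eqref{eq:drift}, Lemma~\ref{lem:step} applies. After a change of sign if necessary, it gives
\[
f-m\le\omega(1-\eps)\qquad\text{where }t=-T\text{ and }V\le40(C_0+1).
\]
Where $V$ is larger we use \eqref{eq:drift} and $2^{-1/4}<0.85$. Thus, everywhere at time $-T$,
\[
-1-\eps_1(0.9V+C_0)\le\frac{f-m}\omega\le1+\eps_1(0.9V-C_0-2).
\]
This proves \eqref{eq:harris} with $m'=m-\eps_1\omega(C_0+1)$. If $\iota>0$, no change of sign occurs, and the upper bound alone gives \eqref{eq:harris} with $m'=0$.

We start at time $-T_1$ with $m=0$ and $\omega=2$. The condition on $\omega$ is preserved, because $(1-\eps_1)\sqrt2>1$. We reach a time $-T_2$ with $\ell^{s/2}\le T_2<2\ell^{s/2}$, at which
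\[
|f-m|\le\omega(1+\eps_1V),\qquad\omega\le C\ell^\alpha .
\]

\medskip\noindent\emph{Step 5: The remaining scales.} By \eqref{eq:lyap}, at time $-\ell$ we have
\[
|f-m|\le2\omega+B'Z^s,\qquad B'=T_2^{-1/2}\ell^{-\mu}.
\]
For $|t|<\ell$, \eqref{eq:beta} gives
\[
-YZ^2=-2\beta\cdot v-\frac{2x\cdot v}{\ell^2}\le\frac C\ell Z(Z+\ell^{j+1}).
\]
Hence $W=(Z+\ell^{j+1})^s$ satisfies $(Y-L)W\ge1-CW/\ell$; here we used $W/\ell\ge r^{-s}\ge1$. As in Step 3, Lemma~\ref{lem:comp} yields
\[
|f-m|\le2\omega+B'e^{C(t+\ell)/\ell}\,W\qquad\text{for }-\ell\le t\le0 .
\]
Since $\delta\le\ell^{a+2}$ and $j<a$, we have $Z\le C\ell^{j+1}$ in $B_{3\delta}(z_0)\cap\{t<0\}$. So $W\le C\ell^{2\mu}$ there, and
\[
|f-m|\le2\omega+CT_2^{-1/2}\ell^\mu\le C\ell^\alpha+C\ell^{s/4}.
\]
Since $\ell$ is at most a fixed power of $\delta$, the proof is complete.
\end{proof}

\section{Proof of the main results}\label{sec:main}

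\begin{proof}[Proof of Theorems~\ref{thm:spec} and~\ref{thm:acc}]
We normalize as in Section~\ref{sec:osc} and show that, at every point $z_0$,
\begin{equation}\label{eq:final}
\osc(z_0,\delta)\le C\delta^\alpha+\omega_g(\delta^\alpha).
\end{equation}
Only small $\delta$ need to be considered.

First let $z_0\in\Sigma$. Either Proposition~\ref{prop:away} applies, or $B_\delta(z_0)$ lies in a ball of radius $2\delta^\alpha$ centered on $\Sigma_0$. In the second case we use Proposition~\ref{prop:graze}. After decreasing $\alpha$, this gives \eqref{eq:final} on $\Sigma$.

Now let $z_0$ be an interior point. Either Proposition~\ref{prop:away}(i) applies, or $B_\delta(z_0)$ lies in a ball of radius $2\delta^\alpha$ centered on $\Sigma$. Decreasing $\alpha$ once more, we obtain \eqref{eq:final} everywhere. Hence $f$ has a continuous representative with the stated modulus.
\end{proof}

The restriction in Theorem~\ref{thm:acc} cannot be removed. For $s<1/2$, the mechanism found by C.~Kim \cite{Kim11} under angular cutoff survives the diffusion.

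\begin{example}\label{ex}
Let $s<1/2$ and $\iota>0$, let $g$ be continuous, and let $\Omega$ be non-convex. Then there is a point $z_0=(0,x_0,v_0)\in\Sigma_0$ such that, for small $t\ne0$, the point $x_0+tv_0$ lies in $\Omega$ at distance at least $ct^2$ from $\partial\Omega$. Fix $1<p<1/(2s)$. For $t<0$ put
\[
Z=\Big(|v-v_0|^2+\frac{|x-x_0-tv_0|^2}{t^2}\Big)^{1/2},\qquad\psi=\min\{1,Z|t|^{-p}\}.
\]
Since $(\partial_t+v\cdot\nabla_x)Z\ge-Z/(4|t|)$, we have $(\partial_t+v\cdot\nabla_x)\psi\ge0$. Also $|L\psi|\le C|t|^{-2sp}$, which is integrable at $t=0$. Because $p>1$, the set $\{Z\le|t|^p\}$ does not meet the boundary for small $|t|$.

Let $f$ be a solution with $|f|,|h|\le1$. Let $T$ be small, and let $m$ be the minimum of $f(-T,\cdot)$ over $\{Z\le T^p\}$. We apply Lemma~\ref{lem:comp} to $-f$, with the barrier $3\psi-m+C\int_{|t|}^T(t')^{-2sp}\d t'$. This gives
\[
\liminf_{t\uparrow0}f(t,x_0+tv_0,v_0)\ge m-CT^{1-2sp}.
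\]
On the other hand, continuity at $z_0$ together with \eqref{eq:bc} would force $f(z_0)=g(z_0)$.

In particular, let $g=h=0$ and $L=-(-\Delta_v)^s$. At time $-T$, prescribe a function in $C_c^\infty(\Omega\times\R^d)$ that takes values in $[0,1]$ and equals $1$ on $\{Z\le T^p\}$. For small $T$, the resulting solution is discontinuous at $z_0$.
\end{example}

\section{Application to the Boltzmann equation}\label{sec:boltz}

We use the Carleman representation and the cancellation lemma \cite{ADVW00} in the form given in \cite{Sil16,ImSi20}. They show that \eqref{eq:boltz} is \eqref{eq:main} with $h=c\,f\,(f*_v|\cdot|^\gamma)$ and $K=K_f$. Weak solutions of \eqref{eq:boltz} are understood accordingly. The kernel $K_f(v,v+\xi)$ is even in $\xi$, and
\begin{equation}\label{eq:Kf}
K_f(v,v+\xi)\asymp|\xi|^{-d-2s}\int_{\{z\perp\xi,\ |z|\ge|\xi|\}}f(v+z)|z|^{\gamma+2s+1}\d z .
\end{equation}
Write $\mathsf B=|v-v_*|^\gamma\mathsf b(\vartheta)$. The definition of $K_f$ and the exchange of pre- and post-collisional velocities give
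\begin{equation}\label{eq:Kdual}
\begin{split}
\int K_f(v,v+\xi)\varphi(\xi)\d\xi&=\iint f(v_*')\,\mathsf B\,\varphi(v'-v)\d\sigma\d v_*,\\
\int K_f(v+\xi,v)\varphi(\xi)\d\xi&=\iint f(v_*)\,\mathsf B\,\varphi(v'-v)\d\sigma\d v_* .
\end{split}
\end{equation}
The next lemma is essentially contained in \cite{Sil16,ImSi20}. We include a proof because \eqref{Kc} asks for bounds that are uniform in the truncation.

\begin{lemma}\label{lem:kernel}
Under \eqref{eq:hydro}, the kernel $K_f$ satisfies \eqref{Kup}, \eqref{Klow} and \eqref{Kc}, and $h$ is bounded on $\{|v|<R\}$. The constants depend on $f$ only through $M_0$.
\end{lemma}

\begin{proof}
By \eqref{eq:hydro}, the functions $f*|\cdot|^\gamma$ and $f*|\cdot|^{\gamma+2s}$ are bounded on $B_R$. This bounds $h$. We will use the identities
\[
|v'-v|=|v-v_*|\sin\tfrac\vartheta2,\qquad\int_{\mathbb S^{d-1}}\int_{z\perp e}\varphi(z)\d z\d e=c_d\int_{\R^d}\frac{\varphi(z)}{|z|}\d z .
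\]
Together with \eqref{eq:Kf} and \eqref{eq:Kdual}, they bound both integrals in \eqref{Kup} by $Cr^{-2s}\,f*|\cdot|^{\gamma+2s}$.

We turn to \eqref{Klow}. There are $r_0,R_0>0$ such that $\int_{r_0<|z|<R_0}f(v+z)\d z\ge1/(2M_0)$. Consider the function
\[
e\mapsto\int_{\{z\perp e,\ r_0<|z|<R_0\}}f(v+z)\d z
\]
on the sphere. It is even and bounded, and its integral is bounded below. So it is bounded below on a symmetric set of directions of measure at least $c$. On the corresponding double cone, $K_f\ge c|\xi|^{-d-2s}$ for $|\xi|<r_0$. Let $B$ be a ball of radius $r$ containing $v$, and let $e_0$ be a unit vector along the line from $v$ to its center. The chord of $B$ through $v$ in direction $e$ has length at least $2r|e\cdot e_0|$. Hence the cone fills a fixed proportion of $B$, which proves \eqref{Klow}.

For \eqref{Kc}, apply the cancellation lemma to the collision kernel $\mathsf B\mathbf 1_{|v'-v|>r}$. By \eqref{eq:Kdual}, it gives $\int_{|\xi|>r}K_f^a(v,v+\xi)\d\xi=f*S_r$, where
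\[
S_r(z)=c|z|^\gamma\int_0^{\pi/2}\Big(\frac{\mathbf 1_{|z|\tan(\vartheta/2)>r}}{\cos^{d+\gamma}(\vartheta/2)}-\mathbf 1_{|z|\sin(\vartheta/2)>r}\Big)\mathsf b(\vartheta)\sin^{d-2}\vartheta\d\vartheta .
\]
The two indicators differ only on an interval on which $\vartheta\asymp r/|z|\le1$. Its length is $O((r/|z|)^3)$. Therefore $|S_r(z)|\le C|z|^\gamma$, and $S_r$ converges pointwise as $r\to0$. This gives the first condition in \eqref{Kc}.

In the second condition, $K_f(v,v+\xi)$ does not contribute, because it is even. For fixed $\vartheta$, the mean of $v'-v$ is $(v_*-v)\sin^2(\vartheta/2)$. So \eqref{eq:Kdual} gives
\begin{align*}
\Big|\int_{\eps<|\xi|<r}\xi\,K_f(v+\xi,v)\d\xi\Big|&\le C\int f(v+z)|z|^{\gamma+1}\min\Big\{1,\frac r{|z|}\Big\}^{2-2s}\d z\\
&\le Cr^{1-2s}\,f*\big(|\cdot|^\gamma+|\cdot|^{\gamma+2s}\big).
\end{align*}
The limit as $\eps\to0$ exists by dominated convergence.
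\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:boltz}]
Part (i) follows from Lemma~\ref{lem:kernel} and Theorem~\ref{thm:spec}.

For (ii), recall that Proposition~\ref{prop:away}(i) needs no boundary condition. It gives the trace of $f$ a modulus of continuity on each compact subset of $\Sigma_+$. The integrand in the definition of $g$ is at most $M_0(1+|\tilde v|)^{-d-2}(\tilde v\cdot n)_+$. So large velocities and nearly grazing velocities contribute uniformly little. Hence $g$ is bounded and has a modulus of continuity, locally in $t$, that depends on $f$ only through $M_0$. We conclude by applying Theorem~\ref{thm:acc} on an interval between $I'$ and $I$.
\end{proof}

\end{document}
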